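\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\Det}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Ob}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ol}{\overline}
\newcommand{\Db}{\overline D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}

\begin{document}

\title[Sharp well-posedness for the Novikov-Veselov equation]{Sharp local well-posedness for the periodic Novikov-Veselov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

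\begin{abstract}
The Novikov-Veselov equation is shown to be locally well-posed for real valued data in $H^s(\T^2)$ if and only if $s>-1$. The mean of the data is arbitrary, and small solutions are global. The proof uses commuting flows attached to the Fermi curve of the periodic Schr\"odinger operator. At the critical regularity $s=-1$ we establish norm inflation, both on $\T^2$ and on $\R^2$. For complex valued periodic data of mean zero the threshold is $s=-\frac12$: above it the solution map is Lipschitz, and below it arbitrarily small data can blow up in arbitrarily short time.
\end{abstract}

\maketitle

\section{Introduction}

The zero energy Novikov-Veselov equation
\begin{equation}\tag{NV}\label{NV}
\partial_tu+(\partial^3+\ol\partial^3)u+3\big(\partial(u\ol\partial^{-1}\partial u)+\ol\partial(u\partial^{-1}\ol\partial u)\big)=0,
\end{equation}
with $\partial=\frac12(\partial_x-i\partial_y)$ and $\ol\partial=\frac12(\partial_x+i\partial_y)$, is an integrable extension of the Korteweg-de Vries equation (KdV) to two space dimensions. It arose in the work of Novikov and Veselov \cite{NV} as an evolution of \emph{real periodic} potentials which preserves the spectral data of the Schr\"odinger operator at one energy level. Bogdanov \cite{Bog} connected it to a modified equation by a Miura map. The polynomial conservation laws of (NV) are indefinite, and on the plane there are smooth solutions which blow up \cite{TT}. The scaling $u\mapsto\lambda^2u(\lambda x,\lambda y,\lambda^3t)$ singles out $s=-1$ as the critical Sobolev index.

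On $\R^2$, local well-posedness in $H^s$ was proved for $s>\frac12$ by Angelopoulos \cite{Ang} and, at nonzero energy, by Kazeykina and Mu\~noz \cite{KM}. Adams and Gr\"unrock \cite{AG} reached $s>-\frac34$, and Chapouto, Correia and Ramos \cite{CCR} recently covered all $s>-1$, leaving the endpoint open. Below $-1$ the solution map is known not to be smooth \cite{Ang}. Inverse scattering gives global solutions under a spectral assumption on the data, see \cite{Per,MP} and in particular the theorem of Nachman, Perry and Tataru \cite{NPT} in $\dot H^{-1}+L^1$.

On $\T^2$ the best result known to us is that of Adams and Gr\"unrock \cite{AG}: local well-posedness for complex data of mean zero in $H^s$, $s>-\frac15$. They ask whether $s$ can be lowered to $-\frac12$, where iteration methods must stop, and whether the condition on the mean can be dropped. The second question is raised again in \cite{CCR}.

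We show that for real periodic data of arbitrary mean the range of well-posedness is exactly $s>-1$. Our counterexample at $s=-1$ also works on the plane, so that the range in \cite{CCR} is optimal at zero energy. For complex data we extend the periodic theorem of \cite{AG} to $s>-\frac12$, which is optimal up to the endpoint.

The main result is a two-dimensional counterpart of the theorem of Kappeler and Topalov \cite{KT} for KdV. From Killip and Vi\c{s}an \cite{KV} we take the idea of approximating the equation by commuting flows. The description of the Fermi curve as two sheets joined by small handles is due to Krichever \cite{Kri} and to Feldman, Kn\"orrer and Trubowitz \cite{FKT}; for rough Dirac potentials see \cite{Sch}. Our flows are superpositions of infinitesimal Moutard transformations. Deformations of this type, their isospectrality and the associated Cauchy-Baker-Akhiezer kernel appear in work of Grinevich with Orlov \cite{GO} and with Taimanov \cite{GT}. The step that makes these tools work down to $s>-1$ is the following. The contribution of each handle to (NV) is a large multiple of a vector field whose flow is \emph{exactly} $2\pi$-periodic, plus a remainder with a summable effect on the low frequencies. The large coefficient can therefore be reduced modulo $2\pi$.

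\section{Setting and main results}

On $\T^2=\R^2/2\pi\Z^2$ the multipliers $\ol\partial^{-1}\partial$ and $\partial^{-1}\ol\partial$ are defined to annihilate constants. A solution is called smooth if it is a smooth function of $t$ with values in $H^\infty=\bigcap_sH^s$. For $s<0$ the nonlinearity is not defined on $H^s$, and as in \cite{KT,KV,CCR} rough solutions are understood as limits of smooth ones.

\begin{theorem}\label{main}
Let $-1<s_0\le s$, $R>0$ and
\[
B=\{u_0\in H^s(\T^2,\R):\|u_0\|_{H^{s_0}}<R\}.
\]
There is $T=T(s_0,R)>0$ such that every smooth $u_0\in B$ is the initial value of a unique smooth real solution of \eqref{NV} on $[-T,T]$. The map $u_0\mapsto u$ has a unique continuous extension
\[
H^s\supset B\to C([-T,T],H^s(\T^2,\R)).
\]
If $R$ is sufficiently small, depending only on $s_0$, then $T$ can be taken arbitrarily large.
\end{theorem}

Replacing $u$ by $u+E/3$ adds the term $E(\ol\partial^{-1}\partial^2+\partial^{-1}\ol\partial^2)u$ to (NV). The local statement therefore holds at every real energy $E$. The next theorem shows that for $s\le-1$ there is no continuous extension on any neighbourhood of zero, however small $T$ is.

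\begin{theorem}\label{ill}
Consider \eqref{NV} on $\T^2$ or on $\R^2$, and let $\e>0$.
\begin{itemize}
\item[(a)] There are $t_0\in(0,\e)$ and a smooth real solution on $[0,t_0]$ with
\[
\|u(0)\|_{H^{-1}}<\e,\qquad\|u(t_0)\|_{H^{-1}}>1/\e.
\]
\item[(b)] If $s<-1$, there are smooth real solutions $u_\lambda$ on intervals $[0,t_\lambda]$, $t_\lambda\to0$, such that $u_\lambda(0)$ and $u_\lambda(t_\lambda)$ converge in $H^s$ to two different smooth functions of norm less than $\e$.
\end{itemize}
\end{theorem}

Theorem \ref{main} depends on the data being real. Let $H^s_0(\T^2)$ be the space of complex valued functions of mean zero in $H^s$, and let $\dot X^T_{s,1/2}$ be the time restricted Bourgain space of \cite{AG}.

\begin{theorem}\label{complex}
\begin{itemize}
\item[(a)] Let $s>-\frac12$ and $R>0$. There is $T>0$ such that for $u_0\in H^s_0(\T^2)$ with $\|u_0\|_{H^s}<R$ there is a unique solution in $\dot X^T_{s,1/2}\cap C([-T,T],H^s_0)$. It is a Lipschitz function of $u_0$.
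\item[(b)] Let $-\frac32\le s<-\frac12$ and $\e>0$. There is a smooth $u_0\in H_0^s(\T^2)$ with $\|u_0\|_{H^s}<\e$ whose solution blows up in $H^s$ before time $\e$.
\end{itemize}
\end{theorem}

We write $z=x+iy$, identify frequencies with points $\xi$ of $\Lambda=\Z+i\Z$, and put $e_\xi=e^{i\re(\xi\bar z)}$. The mean of $f$ is $[f]=\hat f(0)$, and $\|f\|_A=\sum|\hat f(\xi)|$. Further $\lb\xi\rb=(1+|\xi|^2)^{1/2}$ and $|\xi|_\infty=\max(|\re\xi|,|\im\xi|)$, and $\Pi_{>N}$ is the projection onto the frequencies $|\xi|_\infty>N$. The operators
\[
D=-2i\ol\partial,\qquad\Db=-2i\partial,\qquad S=\Db^{-1}D
\]
have the symbols $\xi$, $\bar\xi$ and $\xi/\bar\xi$. Note that $\ol{Df}=-\Db\,\bar f$. For real $u$, the function $q(t)=-4u(8t)$ solves
\begin{equation}\label{eq}
\partial_tq=2\re\big(iZ(q)\big),\qquad Z(q)=D^3q+3D(qSq).
\end{equation}
The Schr\"odinger operator belonging to \eqref{eq} is $L=D\Db+q=-\Delta+q$.

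Smooth real solutions are unique, on $\T^2$ and on $\R^2$. Indeed, if $v=q-\tilde q$ is the difference of two of them, integration by parts gives
\[
\frac{d}{dt}\|v\|_{L^2}^2=6\int\tilde q\,v\,Pv+O(\|v\|_{L^2}^2),
\]
where $P$ is the real skew-adjoint multiplier with symbol $2i\re(\xi^3)/|\xi|^2$. The integral equals $\frac12\int v(\tilde qP-P\tilde q)v$. The commutator is bounded on $L^2$ because the symbol is Lipschitz, and Gronwall's lemma applies.

In Sections 3--5 we fix
\[
\sigma=\min(s_0+1,\tfrac12),\qquad\delta=\sigma/2,\qquad\|q\|=\|q\|_{H^{\sigma-1}},
\]
and work in the ball $\B=\{q\in H^{\sigma-1}(\T^2,\R):\|q\|<5R\}$. The space $H^{1+\sigma}$ is an algebra of continuous functions which acts on $H^\sigma$ and $H^{\sigma-1}$, and $H^\sigma\cdot H^\sigma\subset H^{\sigma-1}$. This justifies all uses of the product rule below.

\section{Bloch solutions and the Fermi curve}

Let $\kappa_*>0$ be a sufficiently small constant depending only on $\sigma$, and let $K_0\ge0$ be the least integer with $R(K_0+1)^{-\delta}\le\kappa_*$. In Sections 3--5, $n$ always denotes a point of $\Lambda$ with $|n|_\infty>K_0$, so that
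\[
\kappa:=R|n|^{-\delta}\le\kappa_*.
\]
In this section implicit constants are independent of $n$ and $R$. We use the weights
\[
h(\xi)=(|n|+|\xi|)^{\sigma-1},\qquad g(\xi)=\lb\xi\rb^{-1}\lb\xi+n\rb^{-1},\qquad w=h/g,
\]
and write $\|f\|_w=\|w\hat f\|_{\ell^2}$, $\|f\|_h=\|h\hat f\|_{\ell^2}$. The weight $g$ is a periodic version of the one in \cite{HT}.

\begin{lemma}\label{HS}
We have $\sum w^{-2}\lesssim|n|^{-2\delta}$. The matrices
\[
h(\xi)|\hat f(\xi-\eta)|w(\eta)^{-1}\qquad\text{and}\qquad g(\xi)^{1/2}|\hat f(\xi-\eta)|g(\eta)^{1/2}
\]
have Hilbert-Schmidt norm $\lesssim|n|^{-\delta}\|f\|$.
\end{lemma}

\begin{proof}
Since $w(\eta)\sim\min(\lb\eta\rb,\lb\eta+n\rb)(|n|+|\eta|)^\sigma$, we have $\sum w^{-2}\lesssim|n|^{-2\sigma}\log(2|n|)$. For the first matrix it suffices to show
\[
\sum_\eta h(\eta+\zeta)^2w(\eta)^{-2}\lesssim|n|^{-2\delta}h(\zeta)^2.
\]
The terms with $|n|+|\eta+\zeta|\ge(|n|+|\zeta|)/10$ are covered by the bound just proved. For the others $9|n|+10|\eta+\zeta|<|\zeta|$, hence $w(\eta)\sim|\zeta|^{1+\sigma}$, and they contribute $\lesssim|\zeta|^{-2}\lesssim|n|^{-2\sigma}h(\zeta)^2$. For the second matrix write $g(\xi)g(\eta)=\frac{h(\xi)}{w(\eta)}\frac{h(\eta)}{w(\xi)}$ and use Cauchy-Schwarz.
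\end{proof}

For $p=(a,b)\in\C^2$ put $E_p=\exp(\frac i2(a\bar z+bz))$ and
\[
L_p=E_p^{-1}LE_p=(D+a)(\Db+b)+q.
\]
A \emph{Bloch solution with quasimomentum} $p$ is a function $E_p\chi$ with $\chi\in H^{1+\sigma}(\T^2)$ and $L_p\chi=0$. As $E_{(\xi,\bar\xi)}=e_\xi$, quasimomenta are defined modulo the vectors $(\xi,\bar\xi)$, $\xi\in\Lambda$. We have $\ol{E_{(a,b)}}=E_{(-\bar b,-\bar a)}$ and $[f_1L_pf_2]=[f_2L_{-p}f_1]$.

We reduce $L_p$ to a $2\times2$ matrix, as is done for Hill's operator in \cite{KaM}. Let
\[
p=(n+\alpha,\beta),\qquad|\alpha|,|\beta|<\tfrac34.
\]
Except at $\xi_1=0$ and $\xi_2=-n$, the symbol $(\xi+n+\alpha)(\bar\xi+\beta)$ has modulus $\sim1/g(\xi)$. Let $G$ be the multiplier which inverts it for $\xi\ne\xi_1,\xi_2$ and vanishes at these two points. By Lemma \ref{HS}, the operator $Gq$ has norm $O(\kappa)$ with respect to $\|\cdot\|_w$. Moreover $\|qe_{\xi_k}\|_h\lesssim R$. So the functions $\Phi_k=(1+Gq)^{-1}e_{\xi_k}$ satisfy
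\[
\hat\Phi_k(\xi_j)=\delta_{jk},\qquad\|\Phi_k-e_{\xi_k}\|_w+\|q\Phi_k\|_h\lesssim R,\qquad L_p\Phi_k=\sum_{j=1}^2M_{jk}e_{\xi_j},
\]
where
\[
M=\diag\big((n+\alpha)\beta,\alpha(\beta-\bar n)\big)+\big(\widehat{q\Phi_k}(\xi_j)\big)_{j,k}.
\]
The kernel of $L_p$ consists of the functions $c_1\Phi_1+c_2\Phi_2$ with $Mc=0$. We normalize the rows and obtain
\begin{equation}\label{m}
\begin{gathered}
m:=\diag(n+\alpha,\beta-\bar n)^{-1}M=\diag(\beta,\alpha)+O(R|n|^{-\sigma}),\\
\Det:=\det m=\alpha\beta+O(\kappa).
\end{gathered}
\end{equation}
These functions are holomorphic, so the derivatives of the errors obey the same bounds for $|\alpha|,|\beta|\le\frac12$.

There are two symmetries. If $\Phi_j^*$ and $M^*$ belong to $(-n,-\alpha,-\beta)$, then
\begin{equation}\label{transp}
M_{jk}=[\Phi_j^*L_p\Phi_k]=M^*_{kj}.
\end{equation}
Since $q$ is real, the map $f\mapsto e_{-n}\bar f$ intertwines $L_{(n+\alpha,\beta)}$ with $L_{(n-\bar\beta,-\bar\alpha)}$. It exchanges $e_{\xi_1}$ and $e_{\xi_2}$, and therefore
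\begin{equation}\label{conj}
M_{22}(-\bar\beta,-\bar\alpha)=\ol{M_{11}(\alpha,\beta)},\qquad M_{21}(-\bar\beta,-\bar\alpha)=\ol{M_{12}(\alpha,\beta)}.
\end{equation}
We define
\[
r_n=\sup_{\alpha,\beta}|M_{12}-\hat q(n)|=\sup_{\alpha,\beta}|M_{21}-\ol{\hat q(n)}|,\qquad\rho_n=\frac{|\hat q(n)|+r_n}{|n|}.
\]
Thus $|m_{12}|+|m_{21}|\lesssim\rho_n$. The remainder $r_n$ is smoother than $q$:

\begin{lemma}\label{smoothing}
For $s\ge\sigma-1$ we have $\big\||n|^{s+\delta}r_n\big\|_{\ell^2}\lesssim_sR\|q\|_{H^s}$.
\end{lemma}

\begin{proof}
The Neumann series gives $r_n\le\sum_{k\ge2}C^kT_k(q,\dots,q)$, where
\[
T_k(f_1,\dots,f_k)=\sum_{\eta_1,\dots,\eta_{k-1}}\ \prod_{j=1}^k|\hat f_j(\eta_j-\eta_{j-1})|\prod_{j=1}^{k-1}g(\eta_j),\qquad\eta_0=-n,\ \eta_k=0.
\]
Put $F_n(f)^2=\sum_\zeta|\hat f(\zeta)|^2\lb\zeta\rb^{-1}\lb\zeta-n\rb^{-1}$. By Lemma \ref{HS},
\[
T_k\le(C|n|^{-\delta})^{k-2}F_n(f_1)F_n(f_k)\prod_{1<j<k}\|f_j\|.
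\]
As $0<\sigma+\delta<1$, the $\ell^2_n$-norm of $|n|^{\sigma+\delta-1}\lb\zeta-n\rb^{-1}$ is at most a constant times
\[
\lb\zeta\rb^{\sigma+\delta-1}\log^{1/2}(2\lb\zeta\rb)\lesssim\lb\zeta\rb^{2\sigma-1}.
\]
Minkowski's inequality gives $\||n|^{\sigma+\delta-1}F_n(f)^2\|_{\ell^2}\lesssim\|f\|^2$. Finally, with $d=s-\sigma+1\ge0$, we have $|n|^d\le k^d\sum_j\lb\eta_j-\eta_{j-1}\rb^d$, which puts the additional weight on a single factor. The norm to be estimated is thus at most a constant times $\sum_{k\ge2}k^{d+1}(C\kappa_*)^{k-2}R\|q\|_{H^s}$.
\end{proof}

Let $\Omega$ be the union of the annuli $\frac18<|a-n|<\frac34$. For $a=n+\alpha$ in such an annulus, Rouch\'e's theorem shows that $\Det(\alpha,\cdot)$ has exactly one zero $b(a)$. It is simple and $O(\kappa)$. The kernel of $L_{(a,b(a))}$ is spanned by $\chi_a=\Phi_1-(m_{21}/m_{22})\Phi_2$, which has mean one. By uniqueness, $b(a)$ and $\chi_a$ are well-defined and holomorphic on $\Omega$, and \eqref{transp} gives $b(-a)=-b(a)$. We put
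\[
\psi_a=E_{(a,b(a))}\chi_a,\qquad\nu(a)=[\psi_{-a}D\psi_a]=-\nu(-a).
\]
From \eqref{m} and $w(-n)\sim|n|^\sigma$ we get $\|\chi_a-1\|_w\lesssim R$. Lemma \ref{HS} and the inequalities $\lb\xi\rb/w(\xi)\lesssim|n|^{1-\sigma}$ and $|\xi+a|/w(\xi)^2\lesssim|n|^{1-2\sigma}$ now yield
\begin{equation}\label{chi}
\|\chi_a-1\|_A\lesssim\kappa,\qquad\|(\Db+b(a))\chi_a\|_{L^2}\lesssim\kappa|a|,\qquad\nu(a)=a(1+O(\kappa)).
\end{equation}
In particular $|\chi_a-1|\le\frac12$. The construction of $b$, $\chi_a$ and $\nu$ works equally for complex $q$ with $\|q\|<6R$, and is holomorphic in $q$. Hence these are smooth functions of $q\in\B$ with bounded derivatives, locally uniformly in $a$.

We call two potentials in $\B$ \emph{isospectral} if they have the same function $b$ on $\Omega$. For $|\alpha|<\frac34$ let $\beta_0(\alpha)=O(\kappa)$ be the unique zero of $m_{11}(\alpha,\cdot)$; it is holomorphic in $\alpha$. Let $\alpha_n=\alpha_n(q)$ be the fixed point of the contraction $\alpha\mapsto-\ol{\beta_0(\alpha)}$ of the disc $|\alpha|\le\frac14$. By \eqref{conj}, both $m_{11}$ and $m_{22}$ vanish at $(\alpha_n,-\bar\alpha_n)$. We regard this point as the centre of the $n$-th handle. The positively oriented circle $|a-n|=\frac14$ is denoted by $\gamma_n$.

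\begin{prop}\label{iso}
Let $q,q_0\in\B$ be isospectral, $s\ge\sigma-1$ and $N\ge K_0$. Then
\begin{align}
\|\Pi_{>N}q\|_{H^s}&\le2\|\Pi_{>N}q_0\|_{H^s}+C_sR(N+1)^{-\delta}(\|q\|_{H^s}+\|q_0\|_{H^s}),\label{tail}\\
\|q\|_{H^s}&\le C_{s,R}(1+\|q_0\|_{H^s}),\label{bound}\\
|\alpha_n(q)-\alpha_n(q_0)|&\lesssim\rho_n(q)^2+\rho_n(q_0)^2.\label{centre}
\end{align}
\end{prop}

\begin{proof}
For $|\alpha|=\frac14$ and $\beta=b(n+\alpha)$ we have $m_{11}=(1+O(\kappa))(\beta-\beta_0(\alpha))$ and $m_{22}=(1+O(\kappa))\alpha$. So $\Det=0$ means
\begin{equation}\label{gap}
b(n+\alpha)-\beta_0(\alpha)=-(1+O(\kappa))\frac{M_{12}M_{21}}{\bar n(n+\alpha)\alpha}=O(\rho_n^2).
\end{equation}
Since $\beta_0$ is holomorphic in the disc, the number $I_n=-\frac{\bar n}{2\pi i}\oint_{\gamma_n}a\,b(a)\,da$ satisfies
\[
\big|I_n-|\hat q(n)|^2\big|\le\tfrac12|\hat q(n)|^2+Cr_n^2.
\]
It is the same for $q$ and $q_0$, whence
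\[
|\hat q(n)|\le2|\hat q_0(n)|+C(r_n(q)+r_n(q_0)).
\]
With Lemma \ref{smoothing} this gives \eqref{tail}. It also gives \eqref{bound} by induction on $s$, if the lemma is used with $\max(s-\delta,\sigma-1)$ in place of $s$. By \eqref{gap} and the maximum principle, the functions $\beta_0$ belonging to $q$ and $q_0$ differ by $O(\rho_n(q)^2+\rho_n(q_0)^2)$ on $|\alpha|\le\frac14$. The same then holds for the fixed points.
\end{proof}

\section{Commuting vector fields}

Let $J(f,\phi)=Df\,\Db\phi-\Db f\,D\phi$. For $a\in\Omega$ we define
\[
\Theta(a)=\frac{J(\psi_a,\psi_{-a})}{\nu(a)}\in H^{\sigma-1}(\T^2),\qquad\text{so that}\qquad\ol{\Theta(a)}=\frac{J(\bar\psi_a,\bar\psi_{-a})}{[\bar\psi_{-a}\Db\,\bar\psi_a]}.
\]
The mean of $\Theta(a)$ vanishes, because
\begin{equation}\label{div}
J(\psi_a,\psi_{-a})=-D(\psi_{-a}\Db\psi_a-\psi_a\Db\psi_{-a}).
\end{equation}
For integers $N\ge K_0$ let $\mathcal C_N$ be the positively oriented contour $|a|_\infty=N+\frac12$, and put
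\[
X_N=\re\frac1{2\pi}\oint_{\mathcal C_N}a^3\Theta\,da,\qquad Y_n=\re\frac1{2\pi}\oint_{\gamma_n}a^3\Theta\,da,\qquad A_n=\frac1{2\pi}\oint_{\gamma_n}\Theta\,da.
\]
Each of these is a smooth, bounded and Lipschitz map $\B\to H^{\sigma-1}$. Cauchy's theorem gives
\begin{equation}\label{split}
X_N=X_K+\sum_{K<|n|_\infty\le N}Y_n\qquad(K_0\le K\le N).
\end{equation}

\begin{lemma}\label{approx}
As $N\to\infty$, $X_N(q)\to2\re(iZ(q))$ in $C^\infty$, uniformly on subsets of $\B$ which are bounded in $C^\infty$.
\end{lemma}

\begin{proof}
All errors below are understood in $C^\infty$. For $a\in\mathcal C_N$ and $\xi\ne0$ we have $|\xi+a||\bar\xi+b(a)|\gtrsim\lb\xi\rb$, and so $\|\chi_a\|_{H^{k+1}}\lesssim1+\|q\chi_a\|_{H^k}$. Thus $\chi_a$ and $\mu_a=\Db\psi_a/\psi_a$ are bounded in $C^\infty$. We have $D\psi_a/\psi_a=a+S\mu_a$, and $L\psi_a=0$ becomes $a\mu_a=-q-D\mu_a-\mu_aS\mu_a$. Iteration gives
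\[
\mu_a=-\frac qa+\frac{Dq}{a^2}-\frac{D^2q+qSq}{a^3}+O(|a|^{-4}).
\]
As $\Db\log(\chi_a\chi_{-a})=\mu_a+\mu_{-a}$, there is a constant $c_a\ne0$ with
\[
\chi_a\chi_{-a}=c_a\big(1+2a^{-2}Sq+O(|a|^{-4})\big).
\]
The range of $S$ consists of functions of mean zero, so
\[
2\nu(a)=\big[\chi_a\chi_{-a}\big(2a+S(\mu_a-\mu_{-a})\big)\big]=2ac_a(1+O(|a|^{-4})).
\]
Now \eqref{div} gives $\Theta(a)=2a^{-2}Dq+2a^{-4}Z(q)+O(|a|^{-5})$, and we integrate.
\end{proof}

Next we show that $Y_n$ is close to a multiple of $A_n$. Put $\omega_n=\re\,(n+\alpha_n)^3$. Real linear maps, in particular differentials, are always extended complex linearly.

\begin{lemma}\label{handle}
The function $A_n(q)$ is real valued. For every bounded real linear functional $l$ on $H^{\sigma-1}(\T^2,\R)$,
\[
|l(Y_n-\omega_nA_n)|\lesssim|n|^2\rho_n^2\sup_{a\in\gamma_n}|l(\Theta(a))|.
\]
\end{lemma}

\begin{proof}
Consider the holomorphic $H^{\sigma-1}$-valued function
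\[
\Xi(\alpha,\beta)=\frac1{(n+\alpha)(\beta-\bar n)}\sum_{j,k}(\adj M)_{kj}\,J(E_p\Phi_k,E_{-p}\Phi_j^*).
\]
At a point where $M$ has rank one, $(\adj M)_{kj}=c_kc^*_j$ with $Mc=0$ and $M^*c^*=0$. Let $f=E_p\sum c_k\Phi_k$ and $f^*=E_{-p}\sum c_j^*\Phi_j^*$ be the corresponding Bloch solutions. The sum in $\Xi$ equals $J(f,f^*)$. Jacobi's formula and \eqref{transp} give $\partial_\beta\det M=[f^*Df]$ and $\partial_\alpha\det M=[f^*\Db f]$.

For $|\alpha|=\frac14$ the only zero of $\Det$ is $\beta=b(n+\alpha)$. For $|\beta|=\frac14$ there is likewise exactly one zero, and it is simple. It is $\alpha=-\ol{b(n-\bar\beta)}$, since $\bar\psi_{n-\bar\beta}$ is a Bloch solution at that point. At these two kinds of zeros we obtain, respectively,
\begin{equation}\label{res}
\Xi/\partial_\beta\Det=\Theta(n+\alpha),\qquad\Xi/\partial_\alpha\Det=\ol{\Theta(n-\bar\beta)}.
\end{equation}
Let $\Theta_{-1}$ be the coefficient of $\alpha^{-1}$ in the Laurent series of $\Theta(n+\alpha)$. Computing the integral of $\Xi/\Det$ over $|\alpha|=|\beta|=\frac14$ by residues, in either order, gives $\Theta_{-1}=-\ol{\Theta_{-1}}$. Hence $A_n=i\Theta_{-1}$ is real.

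Let $\vartheta=l(\Xi)$, and let $H$ be the supremum in the statement. By \eqref{res}, $|\vartheta|\lesssim H$ at both kinds of zeros. We shall change $\vartheta$ by a multiple of $\Det$ so that this bound holds on the whole bidisc $|\alpha|,|\beta|\le\frac14$. On the algebra of functions continuous on this bidisc and holomorphic inside, define bounded operators $\mathsf P,\mathsf Q$ by
\[
\mathsf Pf=f(\alpha,0)+f(0,\beta)-f(0,0),\qquad f=\mathsf Pf+\alpha\beta\,\mathsf Qf.
\]
By \eqref{m} we can solve $f-(\alpha\beta-\Det)\mathsf Qf=\vartheta$. Then $\vartheta=\tilde\vartheta+\Det\,\mathsf Qf$ with $\tilde\vartheta=\mathsf Pf=\mathsf P\tilde\vartheta$. The zeros considered above lie within $O(\kappa)$ of the axes. So the Schwarz lemma gives
\[
|\tilde\vartheta(\alpha,0)|+|\tilde\vartheta(0,\beta)|\lesssim H+\kappa\|\tilde\vartheta\|_\infty\qquad(|\alpha|=|\beta|=\tfrac14).
\]
From $\tilde\vartheta=\mathsf P\tilde\vartheta$ and the maximum principle we conclude that $\|\tilde\vartheta\|_\infty\lesssim H$.

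Put $F(\alpha)=(n+\alpha)^3-(n+\alpha_n)^3=O(|n|^2)$. As $A_n$ is real, $l(Y_n-\omega_nA_n)$ is the real part of
\[
\frac1{4\pi^2i}\iint\frac{F\tilde\vartheta}{\Det}\,d\beta\,d\alpha=\frac1{4\pi^2i}\iint\frac{F\tilde\vartheta}{m_{11}m_{22}}\,d\beta\,d\alpha+O(|n|^2\rho_n^2H),
\]
with integration over $|\alpha|=|\beta|=\frac14$. In the last integral we take the residue at $\beta=\beta_0(\alpha)$. The resulting denominator $(m_{22}\,\partial_\beta m_{11})(\alpha,\beta_0(\alpha))$ has just one zero in the disc, a simple one at $\alpha_n$. Since $F(\alpha_n)=0$, the integral vanishes.
\end{proof}

We turn to the algebraic properties of the vector fields. Let $f,\phi$ be Bloch solutions, and suppose that the sum $p$ of their quasimomenta is not of the form $(\xi,\bar\xi)$ with $\xi\in\Lambda$. Then there is a unique $W=W(f,\phi)\in E_pH^{1+\sigma}(\T^2)$ with
\begin{equation}\label{W}
DW=fD\phi-\phi Df,\qquad\Db W=\phi\Db f-f\Db\phi.
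\end{equation}
Indeed, the two equations are compatible, both giving $D\Db W=-J(f,\phi)$, and each Fourier coefficient of $E_p^{-1}W$ is determined by at least one of them. Clearly $W$ is antisymmetric.

Let $f,f^*$ be Bloch solutions with opposite quasimomenta. For Bloch solutions $\phi_1,\phi_2$ such that $F_j=W(f,\phi_j)$ and $F_j^*=W(f^*,\phi_j)$ are defined, put
\[
\phi_j'=f^*F_j-fF_j^*,\qquad U=F_1F_2^*-F_1^*F_2.
\]
We claim that, with the prime acting by the product rule,
\begin{gather}
L\phi_j'+2J(f,f^*)\phi_j=0,\label{lin}\\
(\phi_1D\phi_2-\phi_2D\phi_1)'=DU,\qquad(\phi_2\Db\phi_1-\phi_1\Db\phi_2)'=\Db U.\label{U}
\end{gather}
For \eqref{lin}, antisymmetrize in $f,f^*$ the identity
\[
L(f^*F_j)=\phi_jJ(f^*,f)-fJ(f^*,\phi_j)-f^*J(f,\phi_j).
\]
For \eqref{U}, note that $D\phi_j'=F_jDf^*-F_j^*Df+\phi_j(fDf^*-f^*Df)$. The last term cancels in $(\phi_1D\phi_2-\phi_2D\phi_1)'$, and what remains is
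\[
F_1DF_2^*-F_1^*DF_2-F_2DF_1^*+F_2^*DF_1=DU.
\]
The computation for $\Db$ is the same.

\begin{prop}\label{commute}
The vector fields $X_N$, $Y_n$, $A_n$ all commute with each other. Their flows preserve the mean of $q$ and the function $b$.
\end{prop}

\begin{proof}
Let $(f,f^*)$ be $(\psi_a,\psi_{-a})$ or its complex conjugate, and let $(\phi_1,\phi_2)$ be $(\psi_{a'},\psi_{-a'})$ or its complex conjugate, where $a'\ne\pm a$. The functions $F_j,F_j^*$ are defined, since $b=O(\kappa_*)$ and $\Omega$ has distance $\frac18$ from $\Lambda$. Let a dot denote the derivative in the direction $\dot q=2J(f,f^*)$.

Multiplying \eqref{lin} for $j=1$ by $\phi_2$ and taking the mean gives $[\dot q\phi_1\phi_2]=0$. On the other hand, differentiating $L_p\chi_{a'}=0$ and its conjugate gives, in any direction,
\[
\nu(a')\,\dot b(a')=-[\dot q\,\psi_{a'}\psi_{-a'}],\qquad\ol{\nu(a')}\,\dot{\bar b}(a')=-[\dot q\,\bar\psi_{a'}\bar\psi_{-a'}].
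\]
So the quasimomenta of $\phi_1,\phi_2$ have derivative zero. By \eqref{lin} and the simplicity of the kernel,
\begin{equation}\label{var}
\dot\phi_j=\phi_j'+c_j\phi_j,\qquad c_j\in\C.
\end{equation}

Write $J(f,f^*)/\nu_0$ and $J(\phi_1,\phi_2)/\nu_1$ for the fields $\Theta$ or $\ol\Theta$ belonging to the two pairs. Here $-2\nu_1$ is the mean of $\phi_1D\phi_2-\phi_2D\phi_1$ or of $\phi_1\Db\phi_2-\phi_2\Db\phi_1$. The constants $c_j$ do not affect the quotient, and $\nu_1'=0$ by \eqref{U}, as $U$ is periodic. The derivative of the second field in the direction of the first is therefore
\[
-\frac{D\Db U}{2\nu_0\nu_1}.
\]
This is symmetric in the two pairs, so the Lie bracket vanishes. By continuity the conclusions extend to $a'=\pm a$, and we integrate in $a$ and $a'$.
\end{proof}

\begin{prop}\label{period}
Every integral curve $q:[0,2\pi]\to\B$ of $A_n$ satisfies $q(2\pi)=q(0)$.
\end{prop}

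\begin{proof}
All spectral parameters in this proof lie in the two annuli $\frac18<|a\mp n|<\frac34$. Let $\Gamma_r$ consist of the two positively oriented circles $|a\mp n|=r$, and let $\epsilon(a)=\mp1$ on the annulus around $\pm n$. Define
\[
k(a',a)=\frac{W(\psi_{-a},\psi_{a'})}{2\nu(a)}.
\]
At each fixed point $z$, the function $k(a',a)-(a'-a)^{-1}$ is holomorphic in both variables. To see this, compute the nonzero Fourier modes of the periodic factor of $W$ from the second equation in \eqref{W}, where the divisor $\bar\xi+b(a')-b(a)$ does not vanish. Compute the zero mode from the first equation. There the divisor is $a'-a$, and the numerator equals $2\nu(a)$ on the diagonal.

In the integral defining $A_n$ we may replace $\gamma_n$ by $|a-n|=r$. We apply \eqref{var} with $(f,f^*)=(\psi_a,\psi_{-a})$, and substitute $a\to-a$ in the term $f^*F_j$. For $a'$ outside $\Gamma_r$ this gives
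\[
\partial_t\psi_{a'}=\frac1{2\pi}\oint_{\Gamma_r}\epsilon(a)k(a',a)\psi_a\,da+c(t,a')\psi_{a'}.
\]
The scalar $c$ is continuous in $t$ and holomorphic in $a'$, because the other terms are and $\psi_{a'}$ has no zeros. We multiply $\psi_{a'}$ by $\exp(-\int_0^tc)$ and redefine $\nu$ and $k$ accordingly. The product $k(a',a)\psi_a$ does not depend on the normalization of $\psi_{\pm a}$, and the singular part of $k$ is unchanged. So we may assume $c=0$. Then \eqref{U} shows that $\partial_t\nu=0$ and, by the uniqueness of $W$ and the same substitution, that
\[
\partial_tk(a',a'')=\frac1{2\pi}\oint_{\Gamma_r}\epsilon(a)k(a',a)k(a,a'')\,da
\]
for $a'\neq a''$ outside $\Gamma_r$.

Fix $z$. Let $\mathcal H$ be the Banach space of functions continuous on the two closed annuli $\frac14\le|a\mp n|\le\frac12$ and holomorphic inside. Define
\[
(\K\varphi)(a')=\frac1{2\pi i}\oint_{\Gamma_r}k(a',a)\varphi(a)\,da\qquad(a'\text{ outside }\Gamma_r).
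\]
This is the projection onto the principal parts of the two Laurent series, plus an integral operator with holomorphic kernel. It is therefore bounded on $\mathcal H$ and of class $C^1$ in $t$. For $a'$ inside $\Gamma_r$ the same integral equals $(\K\varphi-\varphi)(a')$. If we regard $\psi(t):a\mapsto\psi_a(t,z)$ as an element of $\mathcal H$, the two evolution equations become
\[
\partial_t\psi=i\K\epsilon\psi,\qquad\partial_t\K=i\K\epsilon(\K-1).
\]
By the second of them, $\psi(0)+\K(t)(e^{it\epsilon}-1)\psi(0)$ solves the first. Uniqueness for linear ordinary differential equations gives
\[
\psi(t)=\psi(0)+\K(t)(e^{it\epsilon}-1)\psi(0).
\]
Hence $\psi(2\pi)=\psi(0)$ for every $z$. Since $q=\Delta\psi_a/\psi_a$, the claim follows.
\end{proof}

\section{The subcritical case}

From now on constants may depend on $R$. Proposition \ref{iso} controls the high frequencies of $q$. To observe the low ones we fix $a_*\in\Omega$ and put $\ell=\log\chi_{a_*}$. On $\B$ this function is bounded in $H^{1+\sigma}$, and
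\[
q=-D\Db\ell-(a_*+D\ell)(b(a_*)+\Db\ell).
\]
For isospectral $q,\tilde q\in\B$ and any $N\ge1$ it follows that
\begin{equation}\label{observe}
|\hat q(\xi)-\hat{\tilde q}(\xi)|\lesssim_\xi\|\nabla(\ell-\tilde\ell)\|_{L^2}\lesssim N^{-\sigma}+\sum_{0<|\zeta|\le N}|\zeta|\,|\hat\ell(\zeta)-\hat{\tilde\ell}(\zeta)|.
\end{equation}
We call the functionals $\re\hat\ell(\zeta)$ and $\im\hat\ell(\zeta)$, $\zeta\ne0$, \emph{observables}.

\begin{lemma}\label{weak}
There is $K_1\ge K_0$ such that for every observable $\Ob$, all $q\in\B$ and all $a\in\Omega$ with $|a|\ge K_1$,
\[
|d\Ob(\Theta(a))-c\,a^{-2}|\lesssim_\Ob|a|^{-2-\delta},
\]
where $c=c(\Ob,q)$ is bounded on $\B$ and independent of $a$.
\end{lemma}

\begin{proof}
Let $\phi=E_{(a_0,b_0)}\chi$ be $\psi_{a_*}$ or $\bar\psi_{a_*}$. It suffices to treat the Fourier coefficient of $\log\chi$ at a frequency $\zeta\ne0$. The functions $v=D\phi/\phi$ and $\tilde v=\Db\phi/\phi$ are periodic and bounded in $L^2$. For large $|a|$ put $p=(a,b)$ with $b=b(a)$, and define periodic functions $P_a,Q_a$ with sum $\chi_a$ by
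\[
2E_p\phi P_a=\psi_a\phi-W(\psi_a,\phi),\qquad2E_p\phi Q_a=\psi_a\phi+W(\psi_a,\phi).
\]
By \eqref{var}, the derivative of $\log\chi$ in the direction $\Theta(a)$ is, up to an additive constant,
\begin{equation}\label{dl}
\nu(a)^{-1}(P_{-a}Q_a-P_aQ_{-a}).
\end{equation}
From \eqref{W} we get
\begin{equation}\label{first}
(D+a+a_0)(\chi Q_a)=\chi_a(D+a_0)\chi,\qquad(\Db+b+b_0)(\chi Q_a)=\chi(\Db+b)\chi_a,
\end{equation}
or equivalently
\begin{equation}\label{dirac}
(D+a)Q_a=vP_a,\qquad(\Db+b)P_a=\tilde vQ_a.
\end{equation}

We first show that $\|\chi Q_a\|_A\lesssim|a|^{-\delta}$. By Cauchy-Schwarz,
\[
\sum_\xi\lb\xi+\eta\rb^{-1}|\hat F(\xi)|\lesssim\lb\eta\rb^{-\delta}\|F\|_{H^\sigma}\qquad(\eta\in\C).
\]
We use this with $F=(D+a_0)\chi$ in the first equation of \eqref{first}, together with $\|\chi_a-1\|_A\lesssim|a|^{-\delta}$. This handles all frequencies with $|\xi+a+a_0|\ge1$. For the boundedly many others $|\bar\xi+b+b_0|\gtrsim|a|$, and we use the second equation and \eqref{chi}.

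It follows that $\|Q_a\|_{L^\infty}+\|P_a-1\|_{L^\infty}\lesssim|a|^{-\delta}$, and then \eqref{dirac} gives
\[
\|P_a-1\|_{H^1}+\|(D+a)Q_a-v\|_{L^2}\lesssim|a|^{-\delta}.
\]
Since $\lb\zeta-\xi\rb|\xi+a|\gtrsim_\zeta|a|$ for all $\xi\in\Lambda$, we conclude that
\begin{align*}
\widehat{P_{-a}Q_a}(\zeta)&=\hat Q_a(\zeta)+O\big(|a|^{-1}\|P_{-a}-1\|_{H^1}\|(D+a)Q_a\|_{L^2}\big)\\
&=a^{-1}\hat v(\zeta)+O(|a|^{-1-\delta}).
\end{align*}
By \eqref{chi}, the Fourier coefficient of \eqref{dl} at $\zeta$ is $2a^{-2}\hat v(\zeta)+O(|a|^{-2-\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We work with \eqref{eq}. Let $q_0$ be real with $\|q_0\|\le R$. We freeze the frequencies at $q_0$ and put
\[
\omega_n^0=\omega_n(q_0),\qquad V_n=Y_n-\omega_n^0A_n.
\]
Let $q\in\B$ be isospectral to $q_0$ and $|n|_\infty>K_1$. As $\oint_{\gamma_n}a^{-2}da=0$, Lemma \ref{weak} gives $|d\Ob(A_n)|\lesssim_\Ob|n|^{-2-\delta}$ at $q$. Lemmas \ref{handle} and \ref{weak} and \eqref{centre} give
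\[
|d\Ob(V_n)|\le|d\Ob(Y_n-\omega_nA_n)|+|\omega_n-\omega_n^0|\,|d\Ob(A_n)|\lesssim_\Ob\rho_n(q)^2+\rho_n(q_0)^2.
\]
By Lemma \ref{smoothing} the sequence $|n|^\sigma\rho_n$ is bounded in $\ell^2$. So at every such $q$, and for $K\ge K_1$,
\begin{equation}\label{sum}
\sum_{|n|_\infty>K}\big(|d\Ob(V_n)|+|d\Ob(A_n)|\big)\le C_\Ob K^{-\delta}.
\end{equation}

\emph{Step 1: A trapping condition.} By \eqref{tail} there is $N_0$, depending only on $\sigma$ and $R$, such that $\|\Pi_{>N_0}q\|\le3R$ for all $q\in\B$ isospectral to $q_0$. By \eqref{observe} there are a finite set $\mathcal F$ of observables and $\e>0$, again depending only on $\sigma$ and $R$, such that the further condition
\begin{equation}\label{trap}
|\Ob(q)-\Ob(q_0)|\le\e\qquad\text{for all }\Ob\in\mathcal F
\end{equation}
implies $\|(1-\Pi_{>N_0})(q-q_0)\|\le R$. In that case $\|q\|\le\sqrt{13}\,R<4R$.

Choose $K\ge K_1$ with $2\pi C_\Ob K^{-\delta}\le\e/2$ for all $\Ob\in\mathcal F$. Then choose $T\in(0,1]$ with $2T\sup_\B|d\Ob(X_K)|\le\e/2$ for all $\Ob\in\mathcal F$.

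\emph{Step 2: The flow of $X_N$ exists on $[-T,T]$.} Let $N>K$. For parameters in the box $|t|<2T$, $|\tau_n|<2$, $|\theta_n|<2\pi$ consider the vector field
\[
V=tX_K+\sum_{K<|n|_\infty\le N}(\tau_nV_n+\theta_nA_n).
\]
Its integral curve $r\mapsto e^{rV}q_0$ consists of potentials isospectral to $q_0$. By \eqref{sum} it satisfies \eqref{trap} for $0\le r\le1$, as long as it exists. It thus stays in the ball of radius $4R$ and exists up to $r=1$. Put $\Psi(t,\tau,\theta)=e^Vq_0$. Since the fields commute,
\[
\partial_t\Psi=X_K(\Psi),\qquad\partial_{\tau_n}\Psi=V_n(\Psi),\qquad\partial_{\theta_n}\Psi=A_n(\Psi).
\]
(For instance, $\partial_{\theta_n}e^{rV}q_0$ and $rA_n(e^{rV}q_0)$ solve the same linear initial value problem in $r$.) By Proposition \ref{period}, $\Psi$ extends to all real $\theta_n$ as a $2\pi$-periodic function, and the three equations persist. In view of \eqref{split},
\[
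q_N(t):=\Psi\big(t,(t)_n,(t\omega_n^0)_n\big),\qquad|t|\le T,
\]
is the integral curve of $X_N$ through $q_0$. In particular it is continuous in $(t,q_0)$.

\emph{Step 3: Convergence.} Let $N'>N$, and use the map $\Psi$ belonging to $N'$. Reduce each $t\omega_n^0$ modulo $2\pi$ to $[-\pi,\pi]$. The parameters of $q_N(t)$ arise from those of $q_{N'}(t)$ by setting $\tau_n=\theta_n=0$ for $|n|_\infty>N$. Integrating \eqref{sum} along the segment between these two points gives
\[
|\Ob(q_{N'}(t))-\Ob(q_N(t))|\le\pi C_\Ob N^{-\delta}
\]
for \emph{every} observable. By \eqref{observe}, each Fourier coefficient of $q_N(t)$ converges as $N\to\infty$, uniformly for $|t|\le T$ and $\|q_0\|\le R$.

If $q_0$ ranges over a compact subset of $H^s$, then \eqref{tail} and \eqref{bound} show that the high frequency tails of $q_N(t)$ are uniformly small in $H^s$. So $q_N$ converges in $C([-T,T],H^s)$, and the limit $q$ depends continuously on $q_0$ in such a compact set. This proves continuity with respect to $q_0\in H^s$, since a convergent sequence together with its limit is compact. If $q_0$ is smooth, the convergence takes place in every Sobolev space, and by Lemma \ref{approx} the limit is the smooth solution of \eqref{eq}. The extension is unique by density.

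\emph{Step 4: Small data.} If $R\le\kappa_*$, then $K_0=0$. The solution $q(t)$ is isospectral to $q_0$ and has the same mean. So \eqref{tail} with $N=0$ gives $\|q(t)\|\le2\|q_0\|+CR^2$, with $C$ independent of $R$. If $CR\le\frac14$ and $\|q_0\|\le R/3$, then $\|q(t)\|<R$. The local construction can then be repeated indefinitely, always comparing with the original $q_0$.
\end{proof}

\section{The critical and the supercritical case}

Here the domain is $\T^2$ or $\R^2$. We use Bogdanov's Miura map in the following form. If $L\psi=0$, the product rule and $\Db Sq=Dq$ give
\[
L\big(D^3\psi+3(Sq)D\psi\big)=-Z(q)\psi.
\]
Let $\ell$ be real, $\psi=e^\ell$ and $q=\Delta\ell+|\nabla\ell|^2$, so that $L\psi=0$ and $\psi\,\partial_tq=-L\partial_t\psi$. Then $q$ solves \eqref{eq} whenever $\partial_t\psi=2\re\big(i(D^3\psi+3(Sq)D\psi)\big)$. In terms of $\ell$ this condition reads
\begin{equation}\label{mNV}
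\partial_t\ell=2\re\Big(i\big(D^3\ell+(D\ell)^3-3D\ell\,S(D\ell\,\Db\ell)\big)\Big).
\end{equation}
We construct solutions made of many wave packets which meet at one point. At that moment $|\nabla\ell|^2$ is close to a Dirac mass, which does not belong to $H^{-1}$.

\begin{proof}[Proof of Theorem \ref{ill}]
Let $\hat g$ be a positive multiple of the characteristic function of $\{|\xi|\le K\}$, $K\ge2$, normalized by $\|g\|_{L^2}=\e<1$. Then $|\widehat{g^2}|\lesssim\e^2$ everywhere and $\widehat{g^2}\gtrsim\e^2$ for $|\xi|\le K$. In particular
\[
\|g^2\|_{H^{-1}}\gtrsim\e^2\sqrt{\log K}.
\]
For $N,\lambda\in\N$ we solve \eqref{mNV} with
\[
\ell(0)=\sqrt{\frac2N}\ g\sum_{j=1}^N\frac{\sin(j\lambda x)}{j\lambda}.
\]
We keep $g$ and $N$ fixed and let $\lambda\to\infty$.

Put $\|\ell\|_{(\rho)}=\|\lb\xi\rb e^{\rho|\xi|/\lambda}\hat\ell\|_{L^1\cap L^2}$. Then $\|\ell(0)\|_{(2)}$ is bounded uniformly in $\lambda$, and the linear group of \eqref{mNV} is isometric in these norms. By Young's inequality, the trilinear form $\mathcal N$ in \eqref{mNV} satisfies
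\[
\|\mathcal N(\ell_1,\ell_2,\ell_3)\|_{(\rho')}\lesssim\frac\lambda{\rho-\rho'}\prod_{j=1}^3\|\ell_j\|_{(\rho)},\qquad0\le\rho'<\rho\le2.
\]
We conjugate by the linear group and use $\lambda t$ as time variable. The nonlinearity is then Lipschitz on bounded sets with constant $O(1/(\rho-\rho'))$, uniformly in $\lambda$. The abstract Cauchy-Kovalevskaya theorem \cite{Nis} gives a smooth real solution for $|t|\le c/\lambda$ with $\|\ell(t)\|_{(1)}\le C$, where $c$ and $C$ do not depend on $\lambda$. By Duhamel's formula, for $|t|\le\lambda^{-2}$ it differs from the linear solution by $O(\lambda^{-1})$ in $\|\cdot\|_{(0)}$.

The linear group has the symbol $e^{2it\re\xi^3}$, and for $\xi=\pm j\lambda+\eta$ with $|\eta|\le K$ we have $2\re\xi^3=\pm2j^3\lambda^3+6j^2\lambda^2\re\eta+O(\lambda)$. Hence, in $L^2\cap L^\infty$,
\[
\nabla\ell(-\lambda^{-2})=\sqrt{\frac2N}\sum_{j=1}^Ng(x-6j^2,y)\cos(j\lambda x-2j^3\lambda)\,(1,0)+O(\lambda^{-1}).
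\]
The same formula without the shifts holds at $t=0$. At both times $\|\nabla\ell\|_{L^2}\to\e$. So $\|\Delta\ell\|_{H^{-1}}\le2\e$ for large $\lambda$, and $\Delta\ell\to0$ in $H^s$ for $s<-1$. In every Sobolev space of negative order,
\[
|\nabla\ell(0)|^2\to g^2,\qquad|\nabla\ell(-\lambda^{-2})|^2\to\mu_N:=\frac1N\sum_{j=1}^Ng^2(x-6j^2,y).
\]
We take $-\lambda^{-2}$ as the initial time. Part (b) follows with $N=1$, since $\mu_1\ne g^2$ and both functions have $H^s$-norm $O(\e^2)$.

For (a), observe that $\hat\mu_N(\xi)=\widehat{g^2}(\xi)\,\frac1N\sum_je^{-6ij^2\re\xi}$. By Weyl's equidistribution theorem, the average tends to zero as $N\to\infty$ whenever $\re\xi/\pi$ is irrational. On $\R^2$ this gives $\mu_N\to0$ in $H^{-1}$. On $\T^2$ only the frequencies with $\re\xi=0$ survive, and
\[
\limsup_{N\to\infty}\|\mu_N\|_{H^{-1}}^2\lesssim\e^4\sum_{k\in\Z}\lb k\rb^{-2}\lesssim\e^4,
\]
uniformly in $K$. Choosing first $K$, then $N$ and finally $\lambda$ large, we obtain $\|q(-\lambda^{-2})\|_{H^{-1}}\lesssim\e$, while $\|q(0)\|_{H^{-1}}$ is as large as we wish.
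\end{proof}

\section{The complex valued case}

For $a,b\in\Z$ consider the sets
\begin{itemize}
\item[(i)] $a(x^2-y^2)+2bxy=c$, where $c\ne0$,
\item[(ii)] $(x+a)(x^2-y^2)=2(y+b)xy$, $\ x\ne0$.
\end{itemize}
The analytic part of Theorem \ref{complex}(a) is contained in the following reduction.

\begin{theorem*}[Adams and Gr\"unrock]
Let $0\le\gamma<1$. Suppose that every square of side length $N\ge2$ contains $O_\e(N^{\gamma+\e})$ lattice points of each set {\rm(i)} and {\rm(ii)}, uniformly in the parameters. Then the conclusion of Theorem \ref{complex}{\rm(a)} holds for $s>\frac{\gamma-1}2$.
\end{theorem*}

See \cite[Propositions 2 and 3, and Section 6]{AG}. In their proof $a$ and $b$ are integer multiples of frequencies. The condition $x\ne0$ omits only the origin if $a\ne0$, and for $a=0$ it omits the line which their bilinear projection removes. They use $\gamma=\frac35$. We combine divisor bounds with the familiar observation that a curve with many lattice points in a box has small coefficients, cf.\ \cite{HB}.

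\begin{lemma}\label{count}
The hypothesis of the preceding theorem holds with $\gamma=0$.
\end{lemma}

\begin{proof}
Suppose that a nondegenerate hyperbola has five lattice points in the square, and move one of them to the origin. The five points determine the conic, so by Cramer's rule it has an equation with integer coefficients of size $N^{O(1)}$. Completing squares maps its lattice points in the square injectively to integer solutions of $X^2-dY^2=k$, where $dk\ne0$ and $d,k,X,Y$ are of size $N^{O(1)}$. There are $O_\e(N^\e)$ such solutions, see \cite[Lemma 3.5]{VW}. This settles (i). It also settles (ii) for $a=0$, where the equation is $x^2-3y^2-2by=0$; for $b=0$ this has no integer solution with $x\ne0$.

Now let $a\ne0$ in (ii). The curve is $\re P(x+iy)=0$ with $P(z)=z^3+(a+ib)z^2$. It is irreducible, because its homogeneous parts $x(x^2-3y^2)$ and $a(x^2-y^2)-2bxy$ are coprime. Suppose that it has ten lattice points in the square, one of them $z_0$. By B\'ezout's theorem they determine the cubic. As the coefficient of $x^3$ is one, Cramer's rule shows that all coefficients of $\re P(z_0+\cdot)$ are of size $N^{O(1)}$. The identity
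\[
4(a+ib)^2=P''(z_0)^2-12P'(z_0)
\]
then gives $|a|+|b|\le N^{O(1)}$.

Write a lattice point of (ii) as $k(p,r)$ with $p,r$ coprime, and put $d=p^2-3r^2\ne0$. Then
\[
kpd=-a(p^2-r^2)+2bpr.
\]
Reduction modulo $p$ gives $p\mid a$. Since $r$ is prime to $d$, reduction modulo $d$ gives $d\mid2(ar-bp)$, and hence $d\mid2(a^2-3b^2)\ne0$. So there are $O_\e(N^\e)$ choices of $(p,d)$. Each of them determines $r$ up to sign, and then $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Part (a) follows from Lemma \ref{count}. For (b) we use complex cnoidal waves; blow-up for complex KdV goes back to \cite{Bir}. For functions of mean zero which do not depend on $y$, the substitution $q(t)=-4u(8t)$ turns (NV) into $\partial_tq=-2\partial_x^3q+12q\partial_xq$. For $0<|h|<1$ this equation has the solution
\[
q=-4\sum_{k\ge1}\frac{kh^k}{1-h^{2k}}\cos k(x+ct),\qquad c=2-48\sum_{k\ge1}\frac{kh^{2k}}{1-h^{2k}}.
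\]
Indeed $q=2\wp(x+ct+\pi\tau)+c/12$, where $h=e^{i\pi\tau}$ and $\wp$ has the periods $2\pi$ and $2\pi\tau$, and $\wp'''=12\wp\wp'$.

Take $h=e^{i\pi/4}N^{-\gamma}$ with $s+2<\gamma<\frac32$, so that $|\im c|\sim N^{-2\gamma}$ for large $N\in\N$. The solution $N^2q(Nx,N^3t)$ has initial $H^s$-norm $O(N^{2+s-\gamma})$. It is smooth until $|h|e^{|\im c|N^3t}=1$, which happens at a time $t\sim N^{2\gamma-3}\log N$. As this time is approached, the moduli of the Fourier coefficients at $kN$, for all $k$ of one sign, tend to values $\sim N^2|k|$. So the $H^s$-norm diverges for $s\ge-\frac32$. It remains to take $N$ large.
\end{proof}

\section{Open questions}

\begin{itemize}
\item[(1)] For complex data Theorem \ref{complex} leaves the endpoint $s=-\frac12$ undecided. The loss $N^\e$ in Lemma \ref{count} prevents us from reaching it.
\item[(2)] Which large real periodic data lead to global solutions? Proposition \ref{iso} controls only the frequencies above a threshold which depends on the size of the solution.
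\item[(3)] The proof of Theorem \ref{ill}(a) exploits that $L^1\not\subset H^{-1}$. It does not exclude a local theory for general data in $H^{-1}+L^1$, the type of critical space suggested by \cite{NPT}.
\end{itemize}

\end{document}
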